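\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Decay of mutual information]{A square-root law for the decay of mutual information in gapped quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a gapped ground state of a finite-range quantum spin system, in any dimension, a set of $m$ spins is nearly in a product state with everything beyond distance $\sqrt m$, up to logarithms. Exponential clustering gives this only at distance of order $m$. An analogous statement holds when $m$ is the mutual information across a given buffer. We deduce the expected decay of mutual information, with a polynomial prefactor, for all one-dimensional regions. In three dimensions, we reduce the area law to an estimate in a finite window of scales. The proof rests on a factorization of an imaginary-time evolution across a buffer of width $L$ that remains valid for times almost of order $L^2$.
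\end{abstract}

\maketitle

\section{Introduction}

A spectral gap above the ground state of a quantum spin system implies exponential decay of correlations \cite{HK,NS}. It is expected to imply much more: a region $X$ should be nearly in a product state with the set $Y$ of all sites farther than $L$ from it, once $L$ exceeds a power of $\log|X|$. In terms of the mutual information, $I(X:Y)$ should be bounded by a polynomial in the size of $X$ times a rapidly decaying function of $L$. This would mean that the erasure of $X$ can be corrected locally, and it would give the area law up to logarithms. Yi, Li, Liu, Li, and Zou \cite{YLLLZ} showed that such a bound holds throughout a gapped phase if it holds for one representative, and they point to the dependence on the size of $X$ as a gap in the general theory. The clustering theorem yields a prefactor exponential in $|X|$, and so says nothing about $I(X:Y)$ until $L$ is of order $|X|$.

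In one dimension this difficulty is overcome in the proofs of the area law \cite{H07,AKLV,BH}. In two dimensions the area law was recently proved from the gap alone \cite{OAI}. That proof first makes the mutual information across a buffer sublinear in the diameter of the region, and then makes it very small by widening the buffer. In three or more dimensions we know of no general bound that improves on the clustering theorem.

In this work we show, in every dimension, that a buffer of width $L$ removes an amount $L^2$ of information, up to logarithms (Theorem~\ref{thm:sqrt}). This settles the question above for one-dimensional regions, such as curves or tubes of bounded width, in a lattice of any dimension (Theorem~\ref{thm:curves}). For a solid cube of side $r$ in $\bZ^\nu$, it lowers the required distance from $r^\nu$ to about $r^{\nu/2}$. In three dimensions $L^2$ is the order of a surface area, and this leads to a dichotomy (Theorem~\ref{thm:3d}). Either the ground state obeys the area law for cubes, or every window of large scales contains a buffer of width proportional to $r$ across which the mutual information is at least $r^2/(\log r)^{12}$. We do not exclude the second alternative. The unconditional area law in three dimensions, and the polynomial prefactor for solid regions, remain open.

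The method is as follows. We replace the Hamiltonian by a sum $K$ of positive local terms that almost annihilate the ground state. This uses the spectral filter of Hastings and Kitaev \cite{H06,Kit}, applied to the GNS Hamiltonian as in \cite[Section 3]{NSY24}, followed by absolute values as in \cite{OAI}. We then multiply the terms of $K$ by affine functions of a complex parameter $z$, and recover $e^{-tK}$ as an average over a circle. For each $z$ on the circle the evolution is an average of random circuits of contractions, and there is a thin shell in which the gates are rare. By moving this shell slowly outward we confine the influence of $X$ for a time almost of order $L^2$.

The real part of our multipliers is essentially the sine-square profile of \cite{GKN}. Diffusive scaling of two-point functions in frustration-free systems is due to Gosset and Huang \cite{GH}. We also use the choice of a cheapest cut from \cite{AKLV}, the convex split method of \cite{ADJ}, and coverings by two families of separated regions as in \cite{BPT,OAI}. None of the theorems of \cite{OAI} is assumed.

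\section{Setup and statement of the main results}

\subsection{Setup and notation}

Let $\Gamma\subset\bZ^\nu$ be finite or infinite, and let $d$ be the $\ell^\infty$ distance of $\bZ^\nu$. We write $b_x(r)=\{y\in\Gamma: d(x,y)\le r\}$, and for $X\subset\Gamma$ we set
\[
X(r)=\{y\in\Gamma: d(y,X)\le r\},\qquad X^c=\Gamma\setminus X .
\]
A set has \emph{size at most $r$} if it is contained in a cube with $r$ lattice points per side. Each site carries a Hilbert space of dimension at most $q$, where $q\ge2$. The algebra of observables supported in $X$ is $\cA_X$.

\begin{assumption}[Interaction]\label{ass:int}
The interaction is a family of self-adjoint terms $h_x\in\cA_{b_x(R)}$, $x\in\Gamma$, with $\|h_x\|\le1$.
\end{assumption}

Let $\delta(A)=\sum_x[h_x,A]$ for local $A$, and let $\tau_t$ be the corresponding dynamics.

\begin{assumption}[Bulk gap]\label{ass:gap}
There are a state $\omega$ and a number $\gamma>0$ such that
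\[
\omega(A^*\delta(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)\quad\text{for all local }A .
\]
\end{assumption}

Both assumptions are in force throughout. We work in the GNS space $\cH$ of $\omega$, with cyclic vector $\Omega$, and suppress the representation. The GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. For finite $\Gamma$, this includes every non-degenerate ground state with gap $\gamma$. We do not assume frustration-freeness, translation invariance, or any gap for subsystems. The letters $C,c$ denote positive constants that depend only on $\nu,q,R,\gamma$ and may change from line to line.

Since $\ker H$ is one-dimensional, $\omega$ is pure \cite[Section 5.3.3]{BR}. Hence $\cH=\cH_X\otimes\cH_{X^c}$ for finite $X$, and $\cA_{X^c}$ is strongly dense in the bounded operators on $\cH_{X^c}$. Every finite or cofinite set $Y$ therefore has a reduced density matrix $\rho_Y$ of finite rank, with von Neumann entropy $S(Y)=S(Y^c)$. Only such sets will occur. We write $XY$ for a disjoint union, and use the standard notation $S(X|Y)$, $I(X:Y)$, and $I(X:Y|E)$.

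The Bures distance $\beta(\rho,\sigma)$ is the least norm distance between purifications of $\rho$ and $\sigma$. It is a metric, it does not increase under channels, and $\beta^2\le\|\rho-\sigma\|_1\le2\beta$. By Uhlmann's theorem, the minimum is attained with one purification fixed in advance. For disjoint $X$ and $Y$ put
\[
\eta(X,Y)=\beta(\rho_{XY},\rho_X\otimes\rho_Y).
\]
For finite $X$, the Alicki--Fannes--Winter continuity bound for conditional entropy \cite[Lemma 2]{W} gives
\begin{equation}\label{afw}
I(X:Y)\le C|X|\,\eta(X,Y)^{1/2}.
\end{equation}
Let $\pi_Z$ be the maximally mixed state on a finite set $Z$. Averaging over the at most $q^{2|Z|}$ Weyl unitaries of $\cA_Z$ shows that every state $\sigma$ on $ZY$ satisfies
\begin{equation}\label{dom}
\sigma\le q^{2|Z|}\,\pi_Z\otimes\sigma_Y .
\end{equation}

\subsection{Main results}

Our estimates involve a finite non-empty set $\Lambda\subset\Gamma$, an integer $L\ge1$, an amount of information $m\ge0$, and an accuracy parameter $\lambda$. These will be subject to
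\begin{equation}\label{cond}
\lambda\ge3+\log(|\Lambda|+L)\qquad\text{and}\qquad L^2\ge C_0\,\lambda^{3\nu+2}(m+\lambda).
\end{equation}
In each statement that refers to \eqref{cond}, $C_0$ is a sufficiently large constant depending only on $\nu,q,R,\gamma$.

\begin{thm}[Square-root law]\label{thm:sqrt}
Suppose that \eqref{cond} holds.
\begin{enumerate}
\item[(i)] If $|\Lambda|\le m$, then $\eta(\Lambda,\Lambda(L)^c)\le e^{-\lambda}$.
\item[(ii)] If $X(L)\subset\Lambda$ and $I(X(L):\Lambda^c)\le m$, then $\eta(X,\Lambda(L)^c)\le e^{-\lambda}$.
\end{enumerate}
\end{thm}

In part (ii) the volumes of the regions enter only through $\lambda$. It says that mutual information $m$ across a buffer disappears when the buffer is widened on both sides by about $\sqrt m$. We do not know whether the exponent $1/2$ can be lowered.

\begin{thm}[One-dimensional regions]\label{thm:curves}
For each $\kappa\ge1$ there are $C',c'>0$, depending only on $\kappa,\nu,q,R,\gamma$, with the following property. If $X$ has size at most $r$ and $|X\cap b_y(n)|\le\kappa n$ for all $y\in\bZ^\nu$ and $n\ge1$, then
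\[
I(X:X(L)^c)\le C'(r+1)^{C'}\exp\big(-c'L^{1/(3\nu+4)}\big)\quad\text{for all }L\ge1 .
\]
\end{thm}

\begin{thm}[A finite-size criterion for the area law]\label{thm:3d}
Let $\nu=3$. There is $r_*$, depending only on $q,R,\gamma$, with the following property. Suppose that for some integer $r_0\ge r_*$,
\begin{equation}\label{window}
I\big(X:X(2^{-15}r)^c\big)\le\frac{r^2}{(\log r)^{12}}
\end{equation}
for all integers $r\in[r_0,r_0^4]$ and all $X\subset\Gamma$ of size at most $r$. Then:
\begin{enumerate}
\item[(i)] $S(Q\cap\Gamma)\le Cr_0\,r^2$ for every $r\geq 1$ and every cube $Q$ of side $r$;
\item[(ii)] $I(X:X(r^{9/10})^c)\le\exp(-r^{1/200})$ for all $X$ of size at most $r$, provided $r$ exceeds a threshold depending only on $r_0,q,R,\gamma$.
\end{enumerate}
\end{thm}

The left side of \eqref{window} is determined by the restriction of $\omega$ to a set of size $O(r_0^4)$. Conclusion (ii) implies \eqref{window} at all large scales, so the criterion is also necessary for that decay.

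\section{Quasi-locality and local decompositions}

We use the Lieb--Robinson bound in the following form \cite{NS,NSY19}. There is $v>0$ such that
\begin{equation}\label{lr}
\|[\tau_t(A),B]\|\le C|X|\,\|A\|\,\|B\|\,e^{v|t|-d(X,Y)}\quad\text{for }A\in\cA_X,\ B\in\cA_Y .
\end{equation}
The same bound holds if any of the terms $h_x$ are omitted. If $\Pi_X$ is the tracial conditional expectation onto $\cA_X$, it follows that
\begin{equation}\label{lr2}
\|\tau_t(h_x)-\Pi_{b_x(n)}\tau_t(h_x)\|\le Ce^{v|t|-n}.
\end{equation}
Let $f_a$ be the centered Gaussian density of variance $a$, and set $\mathcal F_a(A)=\int f_a(t)\tau_t(A)\,dt$. Since $\mathcal F_a(A)\Omega=e^{-aH^2/2}A\Omega$, the gap gives
\begin{equation}\label{filter}
\|\mathcal F_a(A)\Omega-\omega(A)\Omega\|\le e^{-a\gamma^2/2}\|A\| .
\end{equation}

\subsection{A Hamiltonian with positive terms}

\begin{lemma}\label{lem:positive}
Let $N\subset\Gamma$ be finite and non-empty, and let $a\ge1$ be an integer. There are operators $K_x\in\cA_{b_x(a)}$, $x\in N(a)$, with $0\le K_x\le1$, and a self-adjoint $K_\infty\ge0$ whose spectral projections commute with $\cA_N$, such that
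\begin{equation}\label{positive}
\|K_\infty\Omega\|+\sum_x\|K_x\Omega\|\le\epsilon,\qquad
K:=K_\infty+\sum_xK_x\ge\frac\gamma2\big(1-|\Omega\rangle\langle\Omega|\big)-\epsilon,
\end{equation}
where $\epsilon=C|N|e^{-ca}$.
\end{lemma}

\begin{proof}
Put $k_x=\mathcal F_a(h_x)-\omega(h_x)$. Then $\|k_x\|\le2$ and $\|k_x\Omega\|\le e^{-a\gamma^2/2}$. Splitting the integral at $|t|=n/(2v)$ and using \eqref{lr2}, we obtain
\begin{equation}\label{tails}
\|k_x-\Pi_{b_x(n)}k_x\|\le Ce^{-cn}\quad\text{for }n\ge a .
\end{equation}
For $U\in\cA_N$ and every $t$ we have $\delta(U)=\sum_x[\tau_t(h_x),U]$. For finitely many interaction terms this is conservation of energy, and \eqref{lr} lets us pass to the limit by dominated convergence. Integrating against $f_a$ gives $\delta(U)=\sum_x[k_x,U]$.

Let $H_1=H-\sum_{x\in N(a)}k_x$. A unitary $U\in\cA_N$ preserves the domain of $H$, and $[H,U]=\delta(U)$ there. By \eqref{tails},
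\[
\|UH_1U^*-H_1\|\le\sum_{x\notin N(a)}\|[k_x,U]\|\le C|N|e^{-ca}.
\]
Let $H_2$ be the average of $UH_1U^*$ over the Weyl unitaries of $\cA_N$. It is self-adjoint on the domain of $H$, its spectral projections commute with $\cA_N$, and $\|H_2-H_1\|\le C|N|e^{-ca}$. Define
\[
K_\infty=\tfrac12|H_2|,\qquad K_x=\tfrac12\big|\Pi_{b_x(a)}k_x\big| .
\]
For self-adjoint $T$ one has $\|\,|T|\Omega\|=\|T\Omega\|$ and $|T|\ge T$. The first fact gives the first bound in \eqref{positive}. The second gives $2K\ge H-C|N|e^{-ca}$, and hence the second bound. Polynomial factors in $a$ have been absorbed by decreasing $c$.
\end{proof}

Suppose that $\epsilon\le\gamma/8$. By the min-max principle, the spectrum of $K$ below $\gamma/4$ is a single simple eigenvalue $E\in[0,\epsilon]$. Let $\Omega'$ be the unit eigenvector with $\langle\Omega,\Omega'\rangle\ge0$, and let $P'=|\Omega'\rangle\langle\Omega'|$. Evaluating \eqref{positive} in $\Omega'$ and using the spectral theorem, we get
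\begin{equation}\label{spectral}
\|\Omega-\Omega'\|^2\le8\epsilon/\gamma,\qquad\|e^{-tK}-e^{-tE}P'\|\le e^{-\gamma t/4}\quad(t\ge0).
\end{equation}

\subsection{From a constant error to an exponentially small one}

\begin{lemma}\label{lem:amplify}
Let $X_1\subset\Lambda_1$ be finite sets with $\eta(X_1,\Lambda_1^c)\le1/4$, and let $\ell\ge1$. If $X(\ell)\subset X_1$, then
\[
\eta(X,\Lambda_1(\ell)^c)^2\le C|\Lambda_1|e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Take two copies of the system, with ground state $\Psi=\Omega\otimes\Omega$ and terms $h_x\otimes1+1\otimes h_x$. The gap is again at least $\gamma$. Let $\mathsf S$ exchange the two copies of $X_1$. On the doubled set $X_1\Lambda_1^c$, the marginals of $\Psi$ and $\mathsf S\Psi$ are each within Bures distance $1/2$ of $(\rho_{X_1}\otimes\rho_{\Lambda_1^c})^{\otimes2}$. By Uhlmann's theorem there is a unitary $V$ on the doubled set $\Lambda_1\setminus X_1$ such that $G=V\mathsf S$ satisfies $\phi:=\langle\Psi,G\Psi\rangle\ge1/2$.

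Let $Z$ be a local observable of the first copy, supported in $X\cup\Lambda_1(\ell)^c$, with $\|Z\|\le1$. Put $Z'=\mathsf SZ\mathsf S$, so that $ZG=GZ'$. Let $\tau^0$ be the doubled dynamics that retains only the terms with $b_x(R)\subset X_1$ or $b_x(R)\subset\Lambda_1^c$. These terms commute with $G$, and so $\tau^0_t(Z)G=G\tau^0_t(Z')$.

At most $C|\Lambda_1|$ terms were omitted, each at distance at least $\ell-2R$ from the support of $Z$. Duhamel's formula and \eqref{lr} give
\[
\|Z\tau_t(G)-\tau_t(G)Z'\|=\|\tau_{-t}(Z)G-G\tau_{-t}(Z')\|\le\min\big\{2,\ C|\Lambda_1|\,|t|\,e^{v|t|-\ell}\big\}.
\]
Thus $\|Z\mathcal F_\ell(G)-\mathcal F_\ell(G)Z'\|\le C|\Lambda_1|e^{-c\ell}$. Take the expectation in $\Psi$ and apply \eqref{filter} to $G$ and $G^*$. This yields
\[
\phi\,\big|\langle\Psi,Z\Psi\rangle-\langle\Psi,Z'\Psi\rangle\big|\le C|\Lambda_1|e^{-c\ell}.
\]
With $Y=\Lambda_1(\ell)^c$, the two expectations are $\Tr\rho_{XY}Z$ and $\Tr(\rho_X\otimes\rho_Y)Z$. By Kaplansky's density theorem, the supremum over $Z$ of their difference is $\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1$.
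\end{proof}

\section{Construction of a factorized imaginary-time evolution}

The central estimate says that $\rho_{\Lambda Y}$ and $\rho_\Lambda\otimes\rho_Y$ cannot be distinguished by a bounded sum of about $e^{L^2}$ product operators. The two sides may share an auxiliary entangled state of any dimension.

\begin{prop}\label{prop:test}
Suppose that \eqref{cond} holds, and put $Y=\Lambda(L)^c$. Let $\cE_1,\cE_2$ be finite-dimensional Hilbert spaces and $\Phi\in\cE_1\otimes\cE_2$ a unit vector. Let $Z=\sum_jO_j\otimes Z_j$ be a finite sum, with $O_j$ acting on $\cH_\Lambda\otimes\cE_1$ and $Z_j$ on $\cH_Y\otimes\cE_2$. If
\[
\|Z\|\le1\qquad\text{and}\qquad\sum_j\|O_j\|\,\|Z_j\|\le e^m,
\]
then
\[
\Big|\Tr\big[\big((\rho_{\Lambda Y}-\rho_\Lambda\otimes\rho_Y)\otimes|\Phi\rangle\langle\Phi|\big)Z\big]\Big|\le e^{-\lambda}.
\]
\end{prop}

Throughout this section $N=\Lambda(L)$, and $K_x,K_\infty$ are given by Lemma~\ref{lem:positive} for a range $a$ to be chosen later. We set
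\begin{equation}\label{params}
u(x)=d(x,\Lambda),\qquad w=\big\lceil8a(2a+1)^\nu\log q\big\rceil,\qquad p_*=\frac1{4e^2(4a+1)^\nu}.
\end{equation}
Note that $u$ is $1$-Lipschitz, $\{u\le j\}=\Lambda(j)$, and $w\ge8a^2$.

\subsection{A single time step}

A complex coefficient $c_x$ with $\operatorname{Re}c_x>0$ will be realized by applying a contraction at the rate
\[
p_x=\frac{|c_x|^2}{2\operatorname{Re}c_x}.
\]
If these rates are small in one shell of width $w$, then the evolution can be cut there.

\begin{lemma}\label{lem:step}
Let $u_0\ge0$ be an integer with $u_0+w\le L$, and let $W=\{x\in\Gamma:u_0<u(x)\le u_0+w\}$. Let $s>0$, and suppose that $\operatorname{Re}c_x>0$ for all $x\in N(a)$ and $sp_x\le p_*$ for all $x\in W$. Then there are a random operator $G$, a random integer $J\ge0$, and a random variable $D\ge0$ with the following properties.
\begin{enumerate}
\item[(a)] $\bE\,G=\exp\big(-s(K_\infty+\sum_xc_xK_x)\big)$ in the weak sense.
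\item[(b)] $G$ is a sum of at most $e^J$ products $AB$ of contractions, where $A\in\cA_{\Lambda(u_0+w)}$ and $B$ commutes with $\cA_{\Lambda(u_0)}$.
\item[(c)] If $J=0$, the single product satisfies $\|A^*\Omega-\Omega\|+\|B\Omega-\Omega\|\le D$.
\item[(d)] $\bE\,e^J\le\exp(2|N|e^{-a})$ and $\bE\,D\le s\big(\|K_\infty\Omega\|+\sum_x|c_x|\,\|K_x\Omega\|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define gates $g_x=1-(c_x/p_x)K_x$. By the choice of $p_x$ we have $|1-c_x/p_x|=1$. Since $0\le K_x\le1$, each $g_x$ is a contraction, and $-c_xK_x=p_x(g_x-1)$.

Take independent Poisson processes on $[0,s]$ with rates $p_x$. If their arrivals are at times $s_1<\dots<s_k$ and sites $x_1,\dots,x_k$, put
\begin{equation}\label{circuit}
G=e^{-(s-s_k)K_\infty}g_{x_k}\cdots e^{-(s_2-s_1)K_\infty}g_{x_1}e^{-s_1K_\infty}.
\end{equation}
Property (a) is the Dyson series for the bounded perturbation $\sum_xp_xg_x$ of $-K_\infty-\sum_xp_x$.

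Let $n_x$ be the number of arrivals at $x$. Join two sites of $W$ if their balls of radius $a$ intersect. A \emph{cluster} is a connected component of $\{x\in W:n_x\ge1\}$, and its support is the union of its balls. Distinct clusters have disjoint supports. A cluster is \emph{crossing} if its support meets both $\{u\le u_0+a\}$ and $\{u>u_0+w-a\}$. A crossing cluster has at least $(w-2a)/(2a)\ge a$ sites. Let $J$ be the total number of arrivals at sites of crossing clusters.

There are at least $w/2$ integers $j$ in $[u_0+a,u_0+w-a]$. A ball of radius $a$ meets both $\Lambda(j)$ and its complement for at most $2a$ of them. We can therefore choose $j$ in this interval so that at most $4aJ/w$ of the arrivals in crossing clusters have their ball split by $\Lambda(j)$.

Modify $\Lambda(j)$ as follows. For each non-crossing cluster, add its support if that support meets $\{u\le u_0+a\}$, and remove it otherwise. The resulting set $\Sigma$ satisfies
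\[
\Lambda(u_0+a)\subset\Sigma\subset\Lambda(u_0+w-a).
\]
Gates with $u(x)\le u_0$ are supported in $\Sigma$, and gates with $u(x)>u_0+w$ in $\Sigma^c$. No gate of a non-crossing cluster is split by $\Sigma$. The factors containing $K_\infty$ commute with $\cA_\Sigma$, because $\Sigma\subset N$. Hence at most $4aJ/w$ factors of \eqref{circuit} act on both sides of the cut.

Expand each such gate in matrix units of $\cA_{b_x(a)\cap\Sigma}$. It becomes a sum of at most $q^{2(2a+1)^\nu}$ tensor products of contractions. By \eqref{params}, $G$ is then a sum of at most $e^J$ terms $A\otimes B$ on $\cH_\Sigma\otimes\cH_{\Sigma^c}$. This proves (b).

If $J=0$, each factor of \eqref{circuit} belongs either to $A$ or to $B$. For contractions $T_i$ one has $\|(T_k\cdots T_1-1)\Omega\|\le\sum_i\|(T_i-1)\Omega\|$. So (c) holds with
\[
D=s\|K_\infty\Omega\|+\sum_xn_x\frac{|c_x|}{p_x}\|K_x\Omega\|,
\]
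and this has the expectation stated in (d).

It remains to bound $\bE\,e^J$. For $x\in W$ we have $sp_x\le p_*\le1/4$, and so
\[
\bE\big[e^{n_x};\,n_x\ge1\big]=e^{(e-1)sp_x}-e^{-sp_x}\le4p_* .
\]
The graph on $W$ has degree at most $\Delta=(4a+1)^\nu$. It therefore has at most $|N|(e\Delta)^k$ connected subsets with $k$ sites. The crossing clusters form a family, possibly empty, of disjoint connected sets with at least $a$ sites each. Summing over all such families and using independence gives
\[
\bE\,e^J\le\exp\Big(|N|\sum_{k\ge a}(4e\Delta p_*)^k\Big)\le\exp(2|N|e^{-a}).\qedhere
\]
\end{proof}

\subsection{Moving the shell}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Let $a=\lceil C_1\lambda\rceil$, and set
\[
n=\lfloor L/(2w)\rfloor,\qquad s=np_*/32,\qquad t=ns .
\]
By \eqref{cond}, we have $|N|\le e^{(\nu+1)\lambda}$ and $n,t\le e^{2\lambda}$. Fix $C_1$ so large that the number $\epsilon$ of Lemma~\ref{lem:positive} satisfies $\epsilon\le\gamma/8$ and
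\begin{equation}\label{small}
\max\big\{t\epsilon,\ \sqrt{\epsilon/\gamma},\ n|N|e^{-a}\big\}\le\zeta:=e^{-\lambda}/100 .
\end{equation}
We have $w\le C\lambda^{\nu+1}$ and $p_*\ge c\lambda^{-\nu}$. For large $C_0$ it follows that $n\ge2$ and
\begin{equation}\label{time}
t\ge cL^2\lambda^{-3\nu-2}\ge\frac4\gamma(m+2\lambda).
\end{equation}

Put $\Xi=\Omega\otimes\Phi$. For a bounded operator $T$ on $\cH$, define
\[
F(T)=\sum_j\langle\Xi,Z_j\,T\,O_j\,\Xi\rangle .
\]
Clearly $|F(T)|\le e^m\|T\|$. Now let $A\in\cA_N$, let $B$ commute with $\cA_\Lambda$, and suppose both are contractions. Then $A$ commutes with every $Z_j$ and $B$ with every $O_j$, so $F(AB)=\langle A^*\Xi,ZB\Xi\rangle$. Consequently
\begin{equation}\label{FAB}
|F(AB)|\le1,\qquad|F(AB)-\langle\Xi,Z\Xi\rangle|\le\|A^*\Omega-\Omega\|+\|B\Omega-\Omega\| .
\end{equation}
These bounds do not involve $m$. We now express $e^{-tK}$ through such products.

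For $z\in\mathbb C$ and $0\le k<n$ define
\[
c_{x,k}(z)=1-z\exp\Big(-2\pi i\,\frac{u(x)-kw}{nw}\Big),\qquad
T_k(z)=\exp\Big(-s\Big(K_\infty+\sum_xc_{x,k}(z)K_x\Big)\Big).
\]
The product $T(z)=T_{n-1}(z)\cdots T_0(z)$ is entire in $z$, and $T(0)=e^{-tK}$. By the mean value property,
\begin{equation}\label{mean}
F(e^{-tK})=\frac1{2\pi}\int_0^{2\pi}F\big(T(z_\theta)\big)\,d\theta,\qquad z_\theta=(1-1/n)e^{i\theta}.
\end{equation}

Fix $\theta\in[0,2\pi)$, and let $l=\lfloor n\theta/2\pi\rfloor$. At $z=z_\theta$ all coefficients satisfy $\operatorname{Re}c_{x,k}\ge1/n$ and $|c_{x,k}|\le2$. If $(l+k)w<u(x)\le(l+k+1)w$, then $2\pi(u(x)-kw)/(nw)$ is within $2\pi/n$ of $\theta$. In this shell, therefore,
\[
|c_{x,k}|\le\frac{1+2\pi}n\le\frac8n,\qquad s\,\frac{|c_{x,k}|^2}{2\operatorname{Re}c_{x,k}}\le\frac{32s}n=p_* .
\]
Since $(l+k+1)w\le L$, Lemma~\ref{lem:step} applies to $T_k(z_\theta)$ with $u_0=(l+k)w$. Take the resulting triples $(G_k,J_k,D_k)$ to be independent, and put $J=\sum_kJ_k$ and $D=\sum_kD_k$. Then $T(z_\theta)=\bE\,G_{n-1}\cdots G_0$. By \eqref{positive} and \eqref{small}, $\bE\,e^J\le1+4\zeta$ and $\bE\,D\le2\zeta$.

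For $k'<k$, a factor $A_{k'}$ from step $k'$ is supported in $\Lambda((l+k)w)$. It thus commutes with every factor $B_k$ from step $k$, and
\[
A_{n-1}B_{n-1}\cdots A_0B_0=(A_{n-1}\cdots A_0)(B_{n-1}\cdots B_0).
\]
Hence $G_{n-1}\cdots G_0$ is a sum of at most $e^J$ products to which \eqref{FAB} applies. Use the second bound of \eqref{FAB} when $J=0$, and the first when $J\ge1$. Since $e^J+1\le3(e^J-1)$ for $J\ge1$,
\[
\big|F(T(z_\theta))-\langle\Xi,Z\Xi\rangle\big|\le\bE\,D+3\,\bE(e^J-1)\le14\zeta .
\]
By \eqref{mean}, the same bound holds with $F(e^{-tK})$ in place of $F(T(z_\theta))$.

We finally evaluate $F(e^{-tK})$ using the gap. By \eqref{spectral} and \eqref{time},
\[
|F(e^{-tK})-e^{-tE}F(P')|\le e^{m-\gamma t/4}\le e^{-2\lambda}\le5\zeta .
\]
Let $\widetilde Z$ be the operator on $\cH\otimes\cH\otimes\cE_1\otimes\cE_2$ obtained from $Z$ by letting $Z_j$ act on the first copy of $\cH$ and $O_j$ on the second. Then $\|\widetilde Z\|=\|Z\|\le1$ and
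\[
F(P')=\big\langle\Omega\otimes\Omega'\otimes\Phi,\ \widetilde Z\,(\Omega'\otimes\Omega\otimes\Phi)\big\rangle .
\]
In particular $|F(P')|\le1$, so dropping the factor $e^{-tE}$ costs at most $\zeta$. Replacing $\Omega'$ by $\Omega$ costs at most $2\|\Omega-\Omega'\|\le6\zeta$, and produces $\Tr[(\rho_\Lambda\otimes\rho_Y\otimes|\Phi\rangle\langle\Phi|)Z]$. The total error is at most $26\zeta<e^{-\lambda}$.
\end{proof}

\section{Proving the main theorems via compression of correlations}

\subsection{Compression}

If the correlations between $X$ and $\Lambda^c$ amount to $m$, then $X$ can be reproduced from shared entanglement and a measurement on $\Lambda$ with about $e^m$ outcomes. This is the convex split method of Anshu, Devabathini, and Jain \cite{ADJ}; we include the version we need. It brings an arbitrary observable into the form required by Proposition~\ref{prop:test}.

\begin{prop}\label{prop:compress}
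Suppose that \eqref{cond} holds. Let $X\subset\Lambda$ and $Y=\Lambda^c$. Assume there are states $\rho'$ on $XY$ and $\sigma$ on $X$ with
\[
\beta(\rho',\rho_{XY})\le\varepsilon\qquad\text{and}\qquad\rho'\le e^m\,\sigma\otimes\rho_Y .
\]
Then $\eta(X,\Lambda(L)^c)\le4\varepsilon+e^{-\lambda}$.
\end{prop}

\begin{proof}
Let $M=\lceil e^{m+8\lambda}\rceil$, and let $X_1,\dots,X_M$ be auxiliary copies of $X$. For an operator $\xi$ on $XY$, let $\xi^{(j)}$ be $\xi$ placed on $X_jY$, tensored with $\sigma$ on each of the other copies. Put $\bar\xi=M^{-1}\sum_j\xi^{(j)}$ and $\chi=\sigma^{\otimes M}\otimes\rho_Y$.

On operators supported in the range of $\chi$, consider the inner product
\[
\langle\xi_1,\xi_2\rangle_\chi=\Tr\big(\xi_1^*\chi^{-1/2}\xi_2\chi^{-1/2}\big).
\]
By H\"older's inequality its norm dominates the trace norm. Let $\xi=\rho'-\sigma\otimes\rho'_Y$, so that $\Tr_X\xi=0$. Then $\xi^{(j)}$ is orthogonal to every operator having $\sigma$ as a tensor factor on $X_j$. In particular, it is orthogonal to $\xi^{(k)}$ for $k\ne j$, and to $\sigma^{\otimes M}\otimes\rho'_Y$. It follows that $\|\xi^{(j)}\|_\chi^2\le\|(\rho')^{(j)}\|_\chi^2\le e^m$, and
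\[
\big\|\overline{\rho'}-\sigma^{\otimes M}\otimes\rho'_Y\big\|_1=\|\bar\xi\|_1\le(e^m/M)^{1/2}\le e^{-4\lambda}.
\]
Since $\xi\mapsto\bar\xi$ is a channel, we conclude that $\beta(\overline{\rho_{XY}},\chi)\le\varepsilon_1:=2\varepsilon+e^{-2\lambda}$.

Let $\cE_2$ be the Hilbert space of $X_1\cdots X_M$, and let $\Phi\in\cE_1\otimes\cE_2$ purify $\sigma^{\otimes M}$. Then $\Xi=\Omega\otimes\Phi$ purifies $\chi$, with purifying space $\cH_\Lambda\otimes\cE_1$. Choose purifications $\Theta_j$ of $\rho_{XY}^{(j)}$ with a common, sufficiently large purifying space $\mathcal K$. The vector $\Theta=M^{-1/2}\sum_j|j\rangle\otimes\Theta_j$ purifies $\overline{\rho_{XY}}$. Uhlmann's theorem gives an isometry
\[
V:\cH_\Lambda\otimes\cE_1\to\mathbb C^M\otimes\mathcal K\qquad\text{with}\qquad\|V\Xi-\Theta\|\le\varepsilon_1 .
\]
Consider the channel that measures $j$ and retains only $X_jY$. It maps $\Theta$ to $\rho_{XY}$. Hence it maps $V\Xi$ to a state $\hat\rho$ with $\beta(\hat\rho,\rho_{XY})\le\varepsilon_1$.

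Let $Y'=\Lambda(L)^c$. Given a contraction $T$ on $XY'$, let $Z_j$ be $T$ acting on $X_jY'$, and put
\[
O_j=V^*(|j\rangle\langle j|\otimes1)V,\qquad Z=\sum_jO_j\otimes Z_j .
\]
The operator $Z$ is a compression of a block diagonal contraction, so $\|Z\|\le1$. Also $\sum_j\|O_j\|\|Z_j\|\le M\le e^{m+9\lambda}$. The expectation of $Z$ in $\rho_{\Lambda Y'}\otimes|\Phi\rangle\langle\Phi|$ is $\Tr\hat\rho_{XY'}T$. Its expectation in $\rho_\Lambda\otimes\rho_{Y'}\otimes|\Phi\rangle\langle\Phi|$ is $\Tr(\hat\rho_X\otimes\rho_{Y'})T$.

After enlarging $C_0$, we may apply Proposition~\ref{prop:test} with $(m+9\lambda,4\lambda)$ in place of $(m,\lambda)$. This gives $\|\hat\rho_{XY'}-\hat\rho_X\otimes\rho_{Y'}\|_1\le e^{-4\lambda}$. The triangle inequality now yields $\eta(X,Y')\le2\varepsilon_1+e^{-2\lambda}\le4\varepsilon+e^{-\lambda}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:sqrt} and \ref{thm:curves}}

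\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
For (i), apply Proposition~\ref{prop:compress} with $X=\Lambda$, $\sigma=\pi_\Lambda$, and $\varepsilon=0$. By \eqref{dom}, its hypothesis holds with $2m\log q$ in place of $m$.

For (ii) we use the substate theorem \cite{JRS,JN}, in the following form. For each $\varepsilon>0$ there is $c_\varepsilon$ such that, whenever two finite-dimensional states have relative entropy $D(\rho\|\varsigma)\le m$, some state $\rho'$ satisfies $\beta(\rho',\rho)\le\varepsilon$ and $\rho'\le e^{c_\varepsilon(m+1)}\varsigma$.

Apply this with $\varepsilon=1/32$ to $\rho_{X(L)\Lambda^c}$ and the product of its marginals. With $\ell=\lfloor L/2\rfloor$ and $C_0$ large, Proposition~\ref{prop:compress} gives
\[
\eta(X(L),\Lambda(\ell)^c)\le\tfrac18+e^{-\lambda}\le\tfrac14 .
\]
Lemma~\ref{lem:amplify} then yields $\eta(X,\Lambda(L)^c)^2\le C|\Lambda(\ell)|e^{-c\ell}$. By \eqref{cond} this is at most $e^{-2\lambda}$.
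\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
In this proof constants may also depend on $\kappa$. Let $n=\lceil\log_2r\rceil$, and let $\lambda\ge C_3\log(r+1)$ be an integer. For $0\le k\le n$ set
\[
\ell_k=C_2(k+1)^2\lambda^{3\nu+2},\qquad\varepsilon_k=(5\cdot3^\nu)^ke^{-\lambda}.
\]
We first choose a large integer $C_2$. We then choose $C_3$ so large that $n\le\lambda$ and $\lambda\ge3+\log(|X(\ell_n)|+\ell_n)$. We claim that
\begin{equation}\label{claim}
\eta(X',X'(\ell_k)^c)\le\varepsilon_k\quad\text{for every $X'\subset X$ of size at most $2^k$.}
\end{equation}
For $k=0$ this is Theorem~\ref{thm:sqrt}(i).

Assume \eqref{claim} for some $k<n$, and let $X'\subset X$ be non-empty and of size at most $2^{k+1}$. Then $|X'|\le\kappa2^k$. For an integer $j$, let $Z$ consist of the points of $X'$ having a coordinate congruent to one of $j+1,\dots,j+\ell_k$ modulo $2^k$. By averaging over $j$, we can arrange that $|Z|\le\nu\kappa\ell_k$. The set $U=X'\setminus Z$ splits into at most $3^\nu$ sets $U_i$ of size at most $2^k$, with mutual distances greater than $\ell_k$.

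Put $\Lambda=X'(\ell_k)$ and $Y=\Lambda^c$. Applying \eqref{claim} to the sets $U_i$ one at a time gives
\[
\beta\Big(\rho_{UY},\ \bigotimes_i\rho_{U_i}\otimes\rho_Y\Big)\le3^\nu\varepsilon_k .
\]
By Uhlmann's theorem, this product state has an extension $\rho'$ to $X'Y$ with $\beta(\rho',\rho_{X'Y})\le3^\nu\varepsilon_k$. By \eqref{dom},
\[
\rho'\le q^{2|Z|}\,\sigma\otimes\rho_Y,\qquad\text{where }\sigma=\pi_Z\otimes\bigotimes_i\rho_{U_i}.
\]
For large $C_2$,
\[
(\ell_{k+1}-\ell_k)^2\ge C_2\lambda^{3\nu+2}\ell_k\ge C_0\lambda^{3\nu+2}(2|Z|\log q+\lambda).
\]
So Proposition~\ref{prop:compress} applies with width $\ell_{k+1}-\ell_k$. It gives $\eta(X',X'(\ell_{k+1})^c)\le4\cdot3^\nu\varepsilon_k+e^{-\lambda}\le\varepsilon_{k+1}$, which proves the claim.

Given $L$, take $\lambda=\lfloor(L/4C_2)^{1/(3\nu+4)}\rfloor$. If $\lambda\ge C_3\log(r+1)$, then $\ell_n\le L$, and the theorem follows from \eqref{claim} with $k=n$ and \eqref{afw}. Otherwise it follows, for large $C'$, from the trivial bound $I(X:X(L)^c)\le2|X|\log q$.
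\end{proof}

\subsection{Proof of Theorem \ref{thm:3d}}

Let $\nu=3$ and $\mu=2^{12}$. Call an integer $r$ a \emph{good scale} if $I(X:X(r/\mu)^c)\le1$ for every $X\subset\Gamma$ of size at most $r$. The next lemma shows that good small scales force a bound of order $r^{3/2}$ at a larger scale $r$. This is well below the threshold $r^2$ in Theorem~\ref{thm:sqrt}.

Given $n\ge1$, put $s_k=\mu^{n+1-k}r_0$ for $1\le k\le n+1$. A \emph{$k$-cell} is a translate of $\{1,\dots,s_k\}^3$ by an element of $s_k\bZ^3$.

\begin{lemma}\label{lem:cover}
Suppose that $s_1,\dots,s_n$ are good scales. Let $\emptyset=G_0\subset G_1\subset\dots\subset G_n$, where $G_k$ is a finite union of $k$-cells, and let $f_k$ be the number of $k$-cells in $G_k\setminus G_{k-1}$. If $Y\subset\Gamma$ is cofinite and $d(Y,G_k)>s_{k+1}$ for $1\le k\le n$, then
\[
I(G_n\cap\Gamma:Y)\le Cr_0^{3/2}\sum_{k=1}^nf_k\,s_k^{3/2}.
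\]
\end{lemma}

\begin{proof}
We construct two families $\cU,\cV$ of disjoint pieces in stages $k=1,\dots,n$. A piece of stage $k$ will be a union of $(k+1)$-cells. At stage $k$, call a $k$-cell of $G_k$ \emph{open} if it is not contained in an earlier piece. Label the $(k+1)$-cells of an open cell by $\{1,\dots,\mu\}^3$, and treat them as follows.
\begin{itemize}
\item Those with at least two coordinates in $\{1,2,\mu-1,\mu\}$ stay uncovered. There are at most $48\mu\le\mu^{3/2}$ of them.
\item Those with one coordinate in $\{1,\mu\}$ and the other two in $\{3,\dots,\mu-2\}$ form six slabs, one along each face. A slab is assigned to $\cV$ unless the $k$-cell across that face lies in an earlier piece of $\cV$. Two such slabs on opposite sides of the same face form a single piece.
\item All the others, including the slabs not assigned to $\cV$, form one piece of $\cU$.
\end{itemize}
Each piece of stage $k$ has size at most $s_k$. Its $s_{k+1}$-neighborhood consists of the $(k+1)$-cells equal or adjacent to its own.

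For a piece of $\cV$, this neighborhood lies in the two $k$-cells sharing its face. Neither of them is in an earlier piece of $\cV$, and the neighborhood avoids the slabs along their other faces. For a piece of $\cU$, the neighborhood lies in its own open cell together with $k$-cells contained in earlier pieces of $\cV$. We have thus shown:
\begin{quote}
The $s_{k+1}$-neighborhood of a piece of stage $k$ meets no other piece of the same family of stage at most $k$. For a piece of $\cU$, it is contained in $G_k$.
\end{quote}

Define $N_1=f_1$ and $N_{k+1}=\mu^{3/2}N_k+f_{k+1}$, with $f_{n+1}=0$. At most $N_k$ cells are open at stage $k$, and
\[
\sum_{k\le n}N_k\le N_{n+1}=\sum_kf_k(s_k/r_0)^{3/2}.
\]
There are at most $7N_{n+1}$ pieces in all. The part $Z$ of $G_n$ that remains uncovered has at most $r_0^3N_{n+1}$ points.

Intersect all these sets with $\Gamma$. List the pieces $U_i$ and $V_i$ of each family in order of increasing stage, and let $U$ and $V$ be their unions. The chain rule gives
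\[
I(G_n\cap\Gamma:Y)=\sum_iI(V_i:Y|V_{<i})+I(Z:Y|V)+\sum_iI(U_i:Y|VZU_{>i}).
\]
The middle term is at most $2|Z|\log q$. If $V_i$ has stage $k$, then $YV_{<i}\subset V_i(s_{k+1})^c$, and so its term is at most $I(V_i:YV_{<i})\le1$. If $U_i$ has stage $k$, then its buffer $B_i=U_i(s_{k+1})\setminus U_i$ is contained in $E_i=VZU_{>i}$. Strong subadditivity and purity give
\[
I(U_i:Y|E_i)=S(U_i|E_i)-S(U_i|E_iY)\le S(U_i|B_i)+S(U_i)=I(U_i:U_i(s_{k+1})^c)\le1 .
\]
The total is at most $Cr_0^3N_{n+1}$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
Let $X$ have size at most $r$, and let $\ell$ be an integer with $\mu r_0\le\ell\le r$. Suppose that all scales in $[r_0,\ell]$ are good. Choose $n$ so that $s_1\le\ell<\mu s_1$, and let every $G_k$, $k\geq1$, be the union of the $1$-cells meeting $X(\ell)$. Then $f_1\le C(r/\ell)^3$, the other $f_k$ vanish, and Lemma~\ref{lem:cover} gives
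\begin{equation}\label{induction}
I(X(\ell):X(3\ell)^c)\le Cr_0^{3/2}r^3\ell^{-3/2}.
\end{equation}

We show by induction that every $r\ge r_0$ is good. Let $X$ be non-empty and of size at most $r$, and put $\ell=\lceil2^{-15}r\rceil$. We claim that
\[
I(X(\ell):X(3\ell)^c)\le m:=4r^2(\log r)^{-12}.
\]
If $2r\le r_0^4$, this follows from \eqref{window} applied to $X(\ell)$ at scale $2r$. If $2r>r_0^4$, then $\mu r_0\le\ell<r$ for large $r_*$. In that case the induction hypothesis and \eqref{induction} bound the left side by $Cr^{15/8}\le m$.

Take $\Lambda=X(3\ell)$, $L=\ell$, and $\lambda=8\log r$. Then $\lambda^{11}(m+\lambda)\le Cr^2/\log r$, so \eqref{cond} holds for large $r_*$. Theorem~\ref{thm:sqrt}(ii) and \eqref{afw} give
\[
I(X:X(4\ell)^c)\le Cr^3e^{-\lambda/2}\le1 .
\]
Since $4\ell\le r/\mu$, the scale $r$ is good.

It follows that \eqref{induction} holds for all $\mu r_0\le\ell\le r$. For $\ell=\lfloor r^{9/10}/4\rfloor$ its right side is at most $Cr_0^{3/2}r^{1.65}$. With this value of $m$ and with $\lambda=r^{1/100}$, we have $\lambda^{11}(m+\lambda)\le Cr_0^{3/2}r^{1.76}$, whereas $\ell^2\ge cr^{1.8}$. For large $r$, conclusion (ii) follows from Theorem~\ref{thm:sqrt}(ii) and \eqref{afw}.

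For (i), choose $n$ so that $s_1\ge r$. Let $G_k$ be the union of the $k$-cells whose $s_k$-neighborhood in $\bZ^3$ is contained in $Q$. These sets increase with $k$, and $G_1=\emptyset$. Moreover $|Q\setminus G_k|\le12r^2s_k$, so $f_k\le12\mu r^2s_k^{-2}$. With $Y=\Gamma\setminus Q$, Lemma~\ref{lem:cover} gives
\[
I(G_n\cap\Gamma:Y)\le Cr_0^{3/2}r^2\sum_ks_k^{-1/2}\le Cr_0r^2 .
\]
By purity and the chain rule,
\[
2S(Q\cap\Gamma)=I(Q\cap\Gamma:Y)\le I(G_n\cap\Gamma:Y)+2|Q\setminus G_n|\log q\le Cr_0r^2 .\qedhere
\]
\end{proof}

\end{document}
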